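\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hh}{H^{1/2}}
\newcommand{\Lh}{L^{1/2}}
\newcommand{\LZ}{L^{1/2}_{Z}G}
\newcommand{\lpol}{L^{\mathrm{pol}}}
\newcommand{\sn}[1]{|#1|_{1/2}}
\newcommand{\wt}{\widetilde}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\diff}{\operatorname{Diff}_{+}(S^{1})}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pf}{\noindent{\sc Proof.}\ }
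\newcommand{\rmk}{\noindent{\sc Remark.}\ }
\newcommand{\halmos}{\ $\Diamond$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Loop Groups at the Critical Sobolev Exponent]
{Positive Energy Representations of Loop Groups at the Critical Sobolev Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the positive energy representations of the loop group of a compact simple Lie group, simply connected or not, extend to loops of class $\Hh$, and that the intertwining action of $\diff$ extends to the Weil--Petersson homeomorphisms. Both classes are optimal. The extended group is the closure of the smooth one in the projective unitary group, and a homeomorphism is implemented if and only if it is Weil--Petersson.
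\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a compact, connected and simply connected simple Lie group with maximal torus $T$, let $Z$ be a subgroup of its centre, and set
\begin{equation}
L_ZG=\{\zeta\in C^\infty(\R,G)\mid \zeta(x+2\pi)\zeta(x)^{-1}\in Z\},
\end{equation}
so that $L_ZG/Z$ is the smooth loop group of $G/Z$. A strongly continuous homomorphism $\pi:L_ZG\to PU(\cH)$ has positive energy if it is intertwined by an action of a finite cover of the rotation group with non--negative spectrum and finite--dimensional eigenspaces.

Toledano Laredo proved two things about the irreducible ones \cite[thm.~6.1]{TL1}. First, they are classified by triples $(\ell,\omega,Z\lambda)$ consisting of a level, a commutator map on $\Hom(\T,T/Z)$ and an orbit of $Z$ in the level $\ell$ alcove. Second, the Segal--Sugawara representation $\rho$ of the universal cover $\cD$ of $\diff$ satisfies
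\begin{equation}\label{eq:intertwine}
\rho(\phi)\pi(\zeta)\rho(\phi)^*=\pi(\zeta\circ\phi^{-1}).
\end{equation}

We determine here the largest groups of loops and of reparametrisations for which this theorem holds. Let $\LZ$ be defined like $L_ZG$, but with maps which are only locally of Sobolev class $\Hh$. Let $\WP$ be the group of Weil--Petersson homeomorphisms of $S^1$, that is the orientation preserving, absolutely continuous $\phi$ with $\log\phi'\in\Hh$, and let $\cW$ be its universal cover. For an irreducible $\pi$ of non--zero level, our main result (theorem \ref{th:main}) says the following.
\begin{enumerate}
\item $\pi$ and $\rho$ extend continuously to $\LZ$ and $\cW$, and \eqref{eq:intertwine} persists. The classification by triples holds for $\LZ$.
\item A homeomorphism of the circle is implemented on $\cH$ if and only if it lies in $\WP$.
\item $\pi(\LZ)\rho(\cW)$ is the closure of $\pi(L_ZG)\rho(\cD)$ in $PU(\cH)$. Its topology is that of $\LZ\rtimes\cW$ modulo a discrete subgroup.
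\item This group has finite index in the normaliser of $\pi(\LZ)$ in $PU(\cH)$.
\end{enumerate}

The best earlier extension theorems that we know of are these. Carpi, Del Vecchio, Iovieno and Tanimoto extended the positive energy representations of $\diff$ to diffeomorphisms of class $H^s$ with $s>3$, and asked how far the regularity can be lowered \cite[\S5]{CDIT}. For certain representations of integral central charge, $s>2$ was reached in \cite{DIT}. The group $\WP$ contains the $H^s$ diffeomorphisms for every $s>3/2$, and theorems \ref{th:vir} and \ref{th:virclosed} answer that question for every central charge. For loops in a general simply connected $G$, Panebianco obtained an extension to $H^{3/2}$ \cite{Pa}.

The critical classes are familiar from free fields. $\Hh$ is the condition for a loop to act on fermionic Fock space \cite{PS}, and the resulting continuity was used for $SU_n$ by Wassermann \cite{Wa}. That $\WP$ is the class implemented for a free boson follows from \cite{Sha,NS,TT,HS}. We pass from free fields to arbitrary highest weights by using the multiplicative dependence of the highest weight matrix coefficient on the weight. Exact formulae of this type are due to Neretin \cite{Ne} for $\diff$. For loop groups, these coefficients and the associated Toeplitz determinants are studied in \cite{PP} and, for $\Hh$ loops in $SU_2$, in \cite{BP}.

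Section \ref{se:groups} introduces the groups. In section \ref{se:loops}, we extend the representations of $LG$ and show that the extension has closed image. In section \ref{se:diff}, we extend the highest weight representations of $\cD$ to $\cW$. Section \ref{se:normaliser} contains the converse statements. There we show that a unitary normalising $\Lh G$ can only act by an $\Hh$ loop of automorphisms of $G$ and a Weil--Petersson reparametrisation. The main theorem is proved in section \ref{se:main}. Section \ref{se:semisimple} carries the extension and the implementation criterion over to all compact semisimple groups, connected or not.

\medskip
\rmk We do not treat twisted loop groups, or groups with a central torus, for which the cocycle need not be invariant under diffeomorphisms. Implementation is always meant in the sense of \eqref{eq:intertwine}. We do not decide whether a unitary which merely permutes the local von Neumann algebras according to a homeomorphism forces the latter to lie in $\WP$.

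\section{The groups $\LZ$ and $\cW$}\label{se:groups}

We collect the properties of these groups which are needed later. They are essentially known. Throughout, $S^1=\R/2\pi\Z$ and Hilbert spaces are separable.

\subsection{Loops of class $\Hh$}\label{ss:loops}
For a function $f$ on $S^1$ with values in a Euclidean space, set
\begin{equation}\label{eq:norm}
\sn f^2=\sum_n|n|\,\|\hat f_n\|^2=\frac1{4\pi^2}\iint\frac{\|f(x)-f(y)\|^2}{|e^{ix}-e^{iy}|^2}\,dx\,dy.
\end{equation}
$\Hh$ is the Hilbert space with norm $(\|f\|_2^2+\sn f^2)^{1/2}$. If $M$ is a closed subset of the target, $\Hh(S^1,M)$ is the closed subset of those $f$ which lie in $M$ almost everywhere. The real--valued functions modulo constants form a Hilbert space $\dot H^{1/2}$, with the continuous symplectic form
\[
B(f,g)=\frac1{2\pi}\int fg'\,dx.
\]

\begin{lemma}\label{le:sobolev}\hfill
\begin{enumerate}
\item Composition with a Lipschitz map on $M$ is continuous on $\Hh(S^1,M)$.
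\item If $M$ is a compact submanifold, the smooth loops are dense in $\Hh(S^1,M)$, and each element takes its values in a single component of $M$.
\item If $M$ is a compact submanifold, a smooth loop $f$ which is $\Hh$--close to a constant $m$ is joined to $m$ by a path in $C^\infty(S^1,M)$. This path tends uniformly to $m$ in $\Hh$ as $f$ does.
\end{enumerate}
\end{lemma}
\pf (1) A convergent sequence has a subsequence which converges almost everywhere, and whose difference quotients in \eqref{eq:norm} are dominated by one $L^2$ function. Apply dominated convergence.

(2) and (3) follow by a standard smoothing argument (see \cite{BN}). Let $f_r(x)=\int f\,d\mu_{r,x}$, $0\le r<1$, be the Poisson integral. Then
\[
\operatorname{dist}(f_r(x),M)\le\Bigl(\int\|f-f_r(x)\|^2d\mu_{r,x}\Bigr)^{1/2}\le\sn f.
\]
The second inequality is Parseval's identity when $r=0$, and follows in general from the M\"obius invariance of \eqref{eq:norm}. The middle term is a seminorm in $f$. It tends to $0$ uniformly in $x$ as $r\to1$ for trigonometric polynomials, and hence for all $f\in\Hh$. Let $\Pi$ be the nearest point projection onto $M$. Then $\Pi f_r$ is smooth for $r$ near $1$ and tends to $f$ by (1), which proves (2). In the situation of (3), $\Pi f_r$ is defined for all $r$ and is at distance $O(\|f-m\|_{\Hh})$ from $m$. It joins $f$ to a constant near $m$.\halmos

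Thus $\Lh K=\Hh(S^1,K)$ is a Polish group for every compact Lie group $K$, and the smooth loop group $LK$ is dense in it. We topologise $\LZ=L_ZG\cdot\Lh G$ so that $\Lh G$ is an open subgroup. Its cosets are represented by the paths $\zeta_\mu(x)=\exp(-ix\mu)$ with $\mu\in\Hom(\T,T/Z)$. Recall that $LG$ is connected and perfect \cite[prop.~3.4.1]{PS}.

We shall use the lifting theorem of \cite{BBM,BC}: an $\Hh$ map from a bounded interval to a compact connected manifold lifts to an $\Hh$ map into a Riemannian covering. For the regular coverings used here, the lift is unique up to a deck transformation. This has three consequences.
\begin{itemize}
\item $\Lh(G/Z)=\LZ/Z$ as groups.
\item Every $\sigma\in\Lh\Aut G$ is of the form $\Ad(\gamma\zeta)\circ a$, with $\gamma\in\Lh G$, $\zeta\in L_{Z(G)}G$ and $a\in\Aut G$. In particular $\Ad(\Lh G)$ has finite index in $\Lh\Aut G$.
\item Every $\psi\in\Hh(S^1,S^1)$ is of the form $\psi(x)=kx+u(x)$, with $u\in\Hh$ real and $k\in\Z$. The integer $k$ is the degree of $\psi$.
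\end{itemize}

\subsection{Weil--Petersson homeomorphisms}
Let $\cW$ be the set of increasing, locally absolutely continuous homeomorphisms $\phi$ of $\R$ which commute with the translation $\tau$ by $2\pi$ and for which $u_\phi=\log\phi'$ lies in $\Hh$. The map $\phi\mapsto(\phi(0),u_\phi)$ is a bijection onto $\R\times\dot H^{1/2}$, and we use it to topologise $\cW$. The smooth elements form the dense subset $\cD$. By a theorem of Shen \cite[thm.~1.1]{She}, $\WP=\cW/\langle\tau\rangle$ is the Weil--Petersson class of Teichm\"uller theory.

Part (1) of the next theorem is in \cite{NS}. Part (2) is in \cite{HS}; see also \cite{TT} and \cite[\S4]{She}.

\begin{theorem}\label{th:known}
Let $\psi$ be an orientation preserving homeomorphism of $S^1$.
\begin{enumerate}
\item $\psi$ is quasisymmetric if and only if $\sn{f\circ\psi}\le C\sn f$ for some $C$ and all smooth $f$. In that case $C$ may be bounded in terms of the quasisymmetry constant, and $f\mapsto f\circ\psi$ extends to an invertible symplectic operator $C_\psi$ on $\dot H^{1/2}$.
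\item A quasisymmetric $\psi$ lies in $\WP$ if and only if the component of $C_\psi$ from positive to negative Fourier modes is Hilbert--Schmidt.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{le:W}
$\cW$ is a Polish group, and its actions on $\Hh$, $\Lh K$ and $\LZ$ by reparametrisation are jointly continuous.
\end{lemma}
\pf Let $\phi_n\to\phi$. The $u_{\phi_n}$ form a relatively compact subset of $\dot H^{1/2}$, which embeds continuously in VMO. By the John--Nirenberg inequality, $\phi_n'$ and $1/\phi'_n$ converge in $L^2$, and the $\phi_n$ are uniformly quasisymmetric (see \cite[lemmas 3.1--3.3]{She}). Hence the maps $\phi_n^{\pm1}$ are absolutely continuous, converge uniformly, and have derivatives bounded in $L^2$.

For smooth $f$, the sequences $f\circ\phi_n^{\pm1}$ are therefore bounded in $H^1$ and uniformly convergent, so they converge in $\Hh$. The same holds for $\phi_n^{\pm1}-\mathrm{id}$. The operators $f\mapsto f\circ\phi_n^{\pm1}$ are uniformly bounded on $\Hh$: theorem \ref{th:known} controls the seminorm, and the Cauchy--Schwarz inequality controls the mean value. This gives joint continuity on $\Hh$. The rest follows from
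\[
u_{\phi\psi}=u_\phi\circ\psi+u_\psi,\qquad u_{\phi^{-1}}=-u_\phi\circ\phi^{-1},\qquad
\zeta_\mu\circ\phi=\zeta_\mu\exp(-i(\phi-\mathrm{id})\mu).
\]
\halmos

\subsection{Continuity of projective representations}\label{ss:polish}
With the strong topology, $PU(\cH)$ is a Polish group. We use the following standard facts about homomorphisms of Polish groups \cite[\S1.2]{BK}.
\begin{itemize}
\item A homomorphism defined on a dense subgroup and continuous at $1$ has a unique continuous extension.
\item A topological embedding has closed image.
\item A continuous homomorphism whose image has finite index is an open map. This is Pettis' theorem combined with the open mapping theorem.
\end{itemize}

\begin{lemma}\label{le:criterion}
Let $\pi$ be an irreducible, continuous projective representation of a connected group $\cG$, and $v$ a unit vector. Let $g_n\in\cG$ be such that $|(\pi(h^{-1}g_nh)v,v)|\to1$ for every $h\in\cG$. If $U_n$ are unitary lifts of $\pi(g_n)$ with $(U_nv,v)\to1$, then $U_n\to1$ strongly.
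\end{lemma}
\pf For each vector $w$ in the orbit of $v$ there are $c_n(w)\in\T$ with $U_nw-c_n(w)w\to0$, and we may take $c_n(v)=1$. If $(w,w')\ne0$, unitarity gives $c_n(w)/c_n(w')\to1$. The $g$ with $(\pi(g)v,v)\ne0$ form a neighbourhood of $1$, so they generate $\cG$. Hence every $w$ in the orbit is linked to $v$ by a finite chain in which consecutive vectors are not orthogonal. So $U_nw\to w$ on a total set.\halmos

\section{The extension to $\Lh G$}\label{se:loops}

We show that a power of each fundamental matrix coefficient of $LG$ is a matrix coefficient of one fermionic representation. This controls all positive energy representations, both from above and from below.

\subsection{Fermionic Fock space}
We recall some facts from \cite[ch.~6 and 10]{PS} and \cite{Wa}. Let $V$ be a finite--dimensional Hilbert space and $\cK=L^2(S^1,V)$. Let $P$ be the projection onto the non--negative Fourier modes. The unitaries $u$ of $\cK$ with finite Hilbert--Schmidt norm $\|[P,u]\|_2$ act projectively on the Fock space $\cF$ by $F(u)a(f)F(u)^*=a(uf)$.

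Let $Q$ be an orthogonal projection with $Q-P$ of finite rank. There is a unit vector $\Omega_Q\in\cF$, unique up to a phase, which is killed by $a(f)$ for $f\in Q\cK$ and by $a(f)^*$ for $f\perp Q\cK$. The modulus of $(F(u)\Omega_Q,\Omega_Q)$ is the product of the cosines of the angles between $Q\cK$ and $uQ\cK$, so that
\[
|(F(u)\Omega_Q,\Omega_Q)|^4=\det\bigl(1-(uQu^*-Q)^2\bigr).
\]
Hence
\begin{equation}\label{eq:det}
1-\|[Q,u]\|_2^2\le|(F(u)\Omega_Q,\Omega_Q)|^4\le\exp\bigl(-\|[Q,u]\|_2^2\bigr).
\end{equation}
Since $\Omega_P$ is cyclic for the $a(f)$ and $a(f)^*$, it follows that
\begin{equation}\label{eq:fock}
u_n\to1\text{ strongly and }\|[P,u_n]\|_2\to0\quad\Longrightarrow\quad F(u_n)\to1\text{ in }PU(\cF).
\end{equation}
Finally, $\|[P,\gamma]\|_2=\sn\gamma$ if $\gamma$ is multiplication by a matrix--valued function.

\subsection{Highest weight coefficients}
Let $\wt{LG}$ be the level one central extension of $LG$ by $\T$. Let $\Lambda_0,\dots,\Lambda_r$ be the fundamental affine weights, $\Lambda_0$ being that of the level one vacuum representation. Each $\Lambda=\sum n_i\Lambda_i$ with integers $n_i\ge0$ is the highest weight of an irreducible unitary representation $(\pi_\Lambda,\cH_\Lambda)$ of $\wt{LG}$. Every positive energy representation of $LG$ is a direct sum of such representations, all of the same level \cite{PS,GW1}, \cite[\S4.2]{TL1}.

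Let $v_\Lambda$ be a unit highest weight vector and set
\[
\varphi_\Lambda(\wt\gamma)=(\pi_\Lambda(\wt\gamma)v_\Lambda,v_\Lambda),\qquad \varphi_i=\varphi_{\Lambda_i}.
\]
Since $v_\Lambda\otimes v_{\Lambda'}$ generates a copy of $\cH_{\Lambda+\Lambda'}$,
\begin{equation}\label{eq:product}
\varphi_\Lambda=\prod_i\varphi_i^{n_i}.
\end{equation}

Take now for $V$ a faithful unitary representation of $G$. Then $\cF$ is a positive energy representation of $LG$ of positive level. We denote the corresponding unitary representation of $\wt{LG}$ again by $F$.

\begin{proposition}\label{pr:fundamental}
For $i=0,\dots,r$ there are an integer $N_i\ge1$ and a projection $P_i$ such that $P_i-P$ has finite rank, $P_0=P$, and
\[
\varphi_i(\wt\gamma)^{N_i}=(F(\wt\gamma)\Omega_{P_i},\Omega_{P_i}).
\]
\end{proposition}
\pf Regard the simple affine roots $\alpha_1,\dots,\alpha_r$ and $\alpha_0=1-\theta$ as affine functions on the fundamental alcove, where $\theta$ is the highest root. Let $x_i$ be the vertex at which all of them except $\alpha_i$ vanish. Thus $x_0=0$. Choose an orthonormal basis of weight vectors of $V$. Let $P_i$ project onto the closed span of the $e^{inx}v$, where $v$ is a basis vector of weight $\nu$ and
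\[
n+\nu(x_i)\ge0.
\]

The Chevalley generators $e_j$ and $f_j$ of the affine algebra change $n+\nu(x_i)$ by $\alpha_j(x_i)$ and $-\alpha_j(x_i)$ respectively. So $P_i\cK$ is invariant under all the $e_j$, under the $f_j$ with $j\ne i$, and under $T$. The finite energy vector $\Omega_{P_i}$ is then an eigenvector of each of these. Since the $e_j$ and $f_j$ shift weights, their eigenvalues are zero.

Thus $\Omega_{P_i}$ is a highest weight vector whose weight vanishes on every simple coroot except the $i$th. That weight is $N_i\Lambda_i$, and $N_i\ge1$ because the level is positive. Now use \eqref{eq:product}.\halmos

\subsection{The extension and its image}

\begin{theorem}\label{th:loops}
Let $\pi$ be the projective representation of $LG$ on a non--zero, finite or countable direct sum of modules $\cH_\Lambda$ of the same level $\ell$.
\begin{enumerate}
\item $\pi$ extends uniquely to a continuous projective representation of $\Lh G$.
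\item If $\ell>0$, the kernel $Z_0$ of the extension is a subgroup of $Z(G)$, and $\pi$ is an isomorphism of topological groups from $\Lh G/Z_0$ onto a closed subgroup of $PU(\cH)$.
\end{enumerate}
\end{theorem}
\pf (1) Let $\gamma\in LG$ tend to $1$ in $\Lh G$. By \eqref{eq:fock}, $F(\gamma)\to1$ projectively, and so $|\varphi_i|\to1$ for all $i$. We must also control the relative phases of the summands.

For $\gamma$ near $1$, let $\wt\gamma$ be the unique lift with $\varphi_0(\wt\gamma)>0$. It depends continuously on $\gamma$ in the smooth topology. As $(F(\wt\gamma)\Omega_P,\Omega_P)>0$, the unitaries $F(\wt\gamma)$ tend strongly to $1$. Hence
\[
\varphi_i(\wt\gamma)^{N_i}\to1.
\]
This holds uniformly along the path from $1$ to $\gamma$ given by lemma \ref{le:sobolev}(3). Along that path $\varphi_i$ is continuous and starts at $1$, so it cannot approach another $N_i$th root of unity. Therefore $\varphi_i(\wt\gamma)\to1$, and $\varphi_\Lambda(\wt\gamma)\to1$ for every $\Lambda$ by \eqref{eq:product}.

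The conjugates $h^{-1}\gamma h$ also tend to $1$, so lemma \ref{le:criterion} gives $\pi_\Lambda(\wt\gamma)\to1$ strongly for all $\Lambda$. Thus $\pi$ is continuous at $1$ and extends.

(2) Choose a summand $\cH_\Lambda$ and an index $i$ with $n_i>0$. By \eqref{eq:det}, \eqref{eq:product} and continuity,
\begin{equation}\label{eq:upper}
|(\pi(\gamma)v_\Lambda,v_\Lambda)|^{4N_i}\le\exp\bigl(-\|[P_i,\gamma]\|_2^2\bigr)\qquad(\gamma\in\Lh G).
\end{equation}

If $\pi(\gamma)=1$, then $\gamma$ commutes with $P_i$. It therefore preserves $P_i\cK\ominus e^{ix}P_i\cK$. This space is spanned by one vector $e^{inx}v$ for each basis vector $v$ of $V$. So every element of the kernel is a trigonometric polynomial. If such a $\gamma$ were non--central at some point, its commutator with a suitable smooth loop supported near that point would be a non--trivial element of the kernel equal to $1$ on an arc. This is impossible, so $\gamma$ is a constant in $Z(G)$.

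Suppose now that $\pi(\gamma_n)\to1$. By \eqref{eq:upper}, $\|[P_i,\gamma_n]\|_2\to0$. Since $R=P-P_i$ has finite rank, $\sn{\gamma_n}$ is bounded. A subsequence therefore converges almost everywhere to some $\gamma\in\Lh G$. Then $\gamma_n^{\pm1}\to\gamma^{\pm1}$ strongly on $\cK$, so $[P_i,\gamma]=0$ and $\|[R,\gamma_n-\gamma]\|_2\to0$. It follows that
\[
\sn{\gamma_n-\gamma}\le\|[P_i,\gamma_n]\|_2+\|[R,\gamma_n-\gamma]\|_2\longrightarrow0.
\]
So $\gamma_n\to\gamma$ in $\Lh G$, and $\gamma\in Z_0$. The same applies to every subsequence. Hence $\pi$ embeds $\Lh G/Z_0$, and the image is closed.\halmos

\begin{corollary}\label{co:maximal}
Assume $\ell>0$. If smooth loops $\gamma_n$ converge in measure to $\gamma$ and $\pi(\gamma_n)$ converges in $PU(\cH)$, then $\gamma\in\Lh G$. In particular, $\pi$ has no continuous extension to the group of continuous loops.
\end{corollary}
\pf By theorem \ref{th:loops}(2), the $\gamma_n$ converge in $\Lh G/Z_0$, and $Z_0$ is finite.\halmos

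\section{The extension to $\cW$}\label{se:diff}

We now apply the same method to $\cD$. The equality $\|[P,\gamma]\|_2=\sn\gamma$ is replaced by a non--linear estimate, which we prove first.

\subsection{The action on half--densities}
Let $\mu$ be the measure $dx\,dt/t^2$ on $S^1\times[-\pi,\pi]$, and put $\Delta u(x,t)=u(x+t)-u(x)$.

\begin{lemma}\label{le:exp}
$E(u)=\|e^{|\Delta u|}-1\|_{L^2(\mu)}$ tends to $0$ as $\sn u\to0$.
\end{lemma}
\pf For $j\ge0$, let $u_j$ be the part of $u$ with frequencies $2^j\le|n|<2^{j+1}$, and set $a_j=\sn{u_j}$. For $p=2$ and $p=\infty$, Parseval's identity and the Cauchy--Schwarz inequality give
\[
\|\Delta u_j(\cdot,t)\|_p\le C\min(1,2^j|t|)\,2^{-j/p}a_j.
\]
By H\"older's inequality this holds for all $p\ge2$, with $C$ independent of $p$.

Decompose the range of $t$ into the shells $2^{-m-1}\pi<|t|\le2^{-m}\pi$. We obtain
\[
\|\Delta u\|_{L^p(\mu)}\le C\|b*a\|_{\ell^p},\qquad b_m=2^{m/p}\min(1,2^{-m})\quad(m\in\Z).
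\]
Now $\|b\|_{\ell^1}\le Cp$ and $\|a\|_{\ell^p}\le\|a\|_{\ell^2}=\sn u$. So $\|\Delta u\|_{L^p(\mu)}\le Cp\sn u$, and
\[
E(u)\le\sum_{k\ge1}\frac{\|\Delta u\|_{L^{2k}(\mu)}^k}{k!}\le\sum_{k\ge1}\bigl(2eC\sn u\bigr)^k.
\]
\halmos

Take $V=\C$. For $\phi\in\cD$, define a unitary of $\cK$ by $S_\phi f=\sqrt{\phi'}\,f\circ\phi$.

\begin{proposition}\label{pr:HS}
If $\phi\in\cD$ tends to $1$ in $\cW$, then $S_\phi\to1$ strongly and $\|[P,S_\phi]\|_2\to0$.
\end{proposition}
\pf We have $\phi\to\mathrm{id}$ uniformly and $\sqrt{\phi'}\to1$ in $L^2$, which gives the first claim.

The operator $P$ has the singular kernel $(2\pi)^{-1}(1-e^{i(x-y)})^{-1}$. For smooth $\phi$, the singularities cancel in $S_\phi PS_\phi^{-1}-P$ (see \cite[\S6.8]{PS}). Write $(1-e^{-it})^{-1}=(it)^{-1}+r(t)$, where $r$ is continuous on $|t|<2\pi$. Put $y=x+t$ with $|t|\le\pi$, and $s=\phi(y)-\phi(x)$. The kernel of $2\pi(S_\phi PS_\phi^{-1}-P)$ is then
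\[
\frac{R-1}{it}+\Bigl(\sqrt{\phi'(x)\phi'(y)}\,r(s)-r(t)\Bigr),\qquad R=\frac ts\sqrt{\phi'(x)\phi'(y)}.
\]
The bracket tends to $0$ in $L^2$, since $s\to t$ uniformly.

To treat the first term, let $u=u_\phi$. Then
\[
R^{-1}=\int_0^1e^{a_\vartheta}d\vartheta,\qquad a_\vartheta=u(x+\vartheta t)-\tfrac12\bigl(u(x)+u(y)\bigr).
\]
Jensen's inequality gives $R\le\int e^{-a_\vartheta}d\vartheta$, and trivially $R\ge2-R^{-1}$. By these two bounds and convexity,
\begin{align*}
|R-1|&\le\int_0^1(e^{|a_\vartheta|}-1)\,d\vartheta\\
&\le\frac12\int_0^1\Bigl(e^{|u(x+\vartheta t)-u(x)|}-1\Bigr)+\Bigl(e^{|u(x+t)-u(x+\vartheta t)|}-1\Bigr)d\vartheta.
\end{align*}
After a rescaling of $t$ and a translation of $x$, the two summands are seen to have $L^2(\mu)$ norms at most $\sqrt\vartheta\,E(u)$ and $\sqrt{1-\vartheta}\,E(u)$. Thus $\|R-1\|_{L^2(\mu)}\le E(u)$, and lemma \ref{le:exp} applies.\halmos

\subsection{Highest weight representations}
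Call $(c,h)$ a unitary pair if the irreducible Virasoro module with central charge $c$ and highest weight $h$ is unitarisable. Every pair with $c\ge1$ and $h\ge0$ is unitary. The completion $\cH_{c,h}$ of such a module carries a unitary representation $\rho_{c,h}$ of the simply connected Virasoro group $\cV$, which is a central extension of $\cD$ by $\R$. The unit highest weight vector $v$ is smooth \cite{GW2,TL2}.

Put $\varphi_{c,h}(g)=(\rho_{c,h}(g)v,v)$. Tensor products give, as before,
\begin{equation}\label{eq:productvir}
\varphi_{c,h}\,\varphi_{c',h'}=\varphi_{c+c',h+h'}.
\end{equation}
All these functions are bounded by $1$. Therefore
\begin{equation}\label{eq:domination}
|\varphi_{c,h}|\ge|\varphi_{c',h'}|^N\qquad\text{if $N\in\mathbb N$, $\ Nc'\ge c+1$ and $Nh'\ge h$.}
\end{equation}

The representation $\phi\mapsto F(S_\phi^{-1})$ has central charge $1$. If $Q$ projects onto the modes $n\ge-1$, then $\Omega_P$ and $\Omega_Q$ are highest weight vectors, of weights $1/8$ and $9/8$ respectively \cite[lecture 4]{KR}.

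\begin{theorem}\label{th:vir}
The projective representation $\rho$ of $\cD$ on a finite or countable direct sum $\bigoplus_j\cH_{c,h_j}$ extends uniquely to a continuous projective representation of $\cW$.
\end{theorem}
\pf Let $\phi\in\cD$ tend to $1$ in $\cW$. By proposition \ref{pr:HS} and \eqref{eq:fock}, $F(S_\phi^{-1})\to1$ projectively. Hence
\begin{equation}\label{eq:ramond}
|\varphi_{1,1/8}|\to1,\qquad\varphi_{1,9/8}/\varphi_{1,1/8}\to1,
\end{equation}
where both quantities are independent of the lift of $\phi$ to $\cV$. By \eqref{eq:domination}, $|\varphi_{c,h}|\to1$ for every unitary pair. Moreover, no $\varphi_{c,h}$ vanishes on the neighbourhood of $1$ where $|\varphi_{1,1/8}|\ge1/2$.

We turn to the relative phases. On that neighbourhood, $\chi_t=\varphi_{1,t}/\varphi_{1,0}$ is a function of $\phi$ for each $t\ge0$. By \eqref{eq:productvir},
\[
\chi_{t+t'}=\chi_t\chi_{t'},\qquad\varphi_{c,h+t}=\varphi_{c,h}\,\chi_t
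\]
whenever the pairs involved are unitary. In particular $\chi_1\to1$, by \eqref{eq:ramond}.

Let $\phi_s$, $0\le s\le1$, be the straight path from $1$ to $\phi$ in the coordinates $\R\times\dot H^{1/2}$. It is a smooth path in $\cD$, and it tends uniformly to $1$ in $\cW$ as $\phi$ does. Let $b_t(\phi)$ be the logarithm of $\chi_t(\phi)$ obtained by continuation along this path. Then $b_t(\phi)$ is additive in $t$, and $b_1(\phi)\to0$.

For fixed $\phi$, the function $b_t(\phi)$ is bounded on $0\le t\le1$. Indeed, lift $\phi_s$ to a smooth path $g_s$ in $\cV$, with left logarithmic derivative $\xi_s$. By \eqref{eq:domination}, $|\varphi_{1,t}(g_s)|\ge2^{-8}$. Also
\[
|\partial_s\varphi_{1,t}(g_s)|\le\|d\rho_{1,t}(\xi_s)v\|.
\]
The right hand side is bounded in $s$ and $t$, because $L_0v=tv$ and $\|L_{-n}v\|^2=2nt+(n^3-n)/12$ for $n>0$.

An additive function which is bounded on an interval is linear. So $b_t=tb_1$, and $\chi_t(\phi)\to1$ for every $t$.

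We may assume $c>0$. Choose the lift $g$ of $\phi$ so that $\varphi_{c,h_1}(g)>0$. Then $\varphi_{c,h_j}(g)\to1$ for all $j$, and lemma \ref{le:criterion} gives $\rho_{c,h_j}(g)\to1$ strongly for all $j$. Thus $\rho$ is continuous at $1$ and extends.\halmos

\section{The normaliser of $\Lh G$}\label{se:normaliser}

In this section $\pi$ and $\pi'$ denote representations of $\Lh G$ as in theorem \ref{th:loops}, of the same level $\ell>0$. We first find the homeomorphisms which can be implemented. We then show that every normalising unitary comes from one of them.

\subsection{Implementable homeomorphisms}
Fix a non--zero $\mathsf h$ in the Lie algebra of $T$. For real $f\in\Hh$, put $e(f)=\exp(f\mathsf h)\in\Lh G$. Choose $\varepsilon>0$ so that $t\mapsto\exp(t\mathsf h)$ embeds $[-\varepsilon,\varepsilon]$ in $G/Z(G)$. For measurable $f$ with $|f|\le\varepsilon$, lemma \ref{le:sobolev}(1) shows that membership and convergence in $\Hh$ are equivalent for $f$ and for $e(f)$ modulo $Z(G)$.

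The non--zero modes of $\mathsf h$ generate a Heisenberg algebra. So $\cH=\cB\otimes M$, where $\cB$ is the bosonic Fock space, and
\begin{equation}\label{eq:weyl}
\pi(e(f))=W(f)\otimes e^{i\hat f_0A}\qquad\text{in }PU(\cH).
\end{equation}
Here $W$ is the Fock representation of the Weyl relations over $\dot H^{1/2}$, and the self--adjoint operator $A$ has pure point spectrum. The identity holds for smooth $f$, and hence for all $f\in\Hh$ by continuity. For a constant $\kappa\ne0$ depending only on $\ell$ and $\mathsf h$, the commutator of $W(f)$ and $W(g)$ is $e^{i\kappa B(f,g)}$. The vacuum expectation of $W(f)$ is $\exp(-|\kappa|\sn f^2/4)$.

If $\psi(x)=kx+u(x)$ lies in $\Hh(S^1,S^1)$ and $g\in\Hh$, set
\[
\int g\,d\psi=k\int g\,dx+2\pi B(g,u).
\]
For smooth $f$ and $g$ we then have
\begin{equation}\label{eq:degree}
B(f\circ\psi,g\circ\psi)=kB(f,g),\qquad\int f\circ\psi\,d\psi=k\int f\,dx.
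\end{equation}
These identities are clear for smooth $u$, and follow in general from lemma \ref{le:sobolev}(1).

\begin{proposition}\label{pr:shale}
Let $\psi:S^1\to S^1$ be measurable and $U$ unitary. Assume that, for all smooth real $f$, the loop $e(f\circ\psi)$ lies in $\Lh G$ and
\[
U\pi(e(f))U^*=\pi'(e(f\circ\psi)).
\]
Then $\psi$ lies in $\Hh(S^1,S^1)$ and has degree $1$. If $\psi$ is a homeomorphism, then $\psi\in\WP$.
\end{proposition}
\pf Taking $f=\varepsilon\cos$ and $f=\varepsilon\sin$ shows that $\psi$ is of class $\Hh$. Conjugation by $U$ preserves commutators, so \eqref{eq:degree} gives $k=1$.

Assume that $\psi$ is a homeomorphism. It then preserves orientation. If $f_n$ are smooth of mean zero and $\sn{f_n}\to0$, then $\pi'(e(f_n\circ\psi))\to1$. The formula for the vacuum expectation gives $\sn{f_n\circ\psi}\to0$. By theorem \ref{th:known}(1), $\psi$ is quasisymmetric and $C_\psi$ is invertible.

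Let $\xi$ be an eigenvector of the operator $A'$ attached to $\pi'$ by \eqref{eq:weyl}. For smooth $f$ of mean zero, the operators $U(W(f)\otimes1)U^*$ preserve $\cB\otimes\xi$. They act there as $\chi(f)W(C_\psi f)$, for some $\chi(f)\in\T$. This representation is irreducible and is contained in a multiple of $W$. So there is a unitary $U_1$ of $\cB$ with
\[
U_1W(f)U_1^*=\chi(f)W(C_\psi f).
\]
The function $\chi$ is a character, and it is continuous for $\sn\cdot$. Hence $\chi(f)=e^{i\kappa B(g,C_\psi f)}$ for some $g\in\dot H^{1/2}$. Multiplying $U_1$ by a Weyl operator, we may assume that $\chi=1$.

By Shale's theorem \cite{Sha}, a symplectic operator is implemented in the Fock representation only if its component from positive to negative modes is Hilbert--Schmidt. Theorem \ref{th:known}(2) concludes the proof.\halmos

\subsection{Automorphisms of $\Lh G$}
The automorphisms of $LG$ are found in \cite[\S3.4]{PS} from the kernels of the evaluation maps. Loops of class $\Hh$ cannot be evaluated at a point, so we work almost everywhere instead. Write $\overline L=\Lh G/Z(G)$.

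\begin{proposition}\label{pr:aut}
Let $\alpha$ be an automorphism of the topological group $\overline L$. There are unique $\sigma\in\Lh\Aut G$ and $\psi\in\Hh(S^1,S^1)$ such that $\alpha(\gamma)=\sigma(\gamma\circ\psi)$ for all $\gamma\in LG$.
\end{proposition}
\pf Let $\g$ be the Lie algebra of $G$ and let $X\in L\g$. The one--parameter group $\alpha(\exp tX)$ lifts to $\Lh G$. The lift is a strongly continuous unitary group on $L^2(S^1,V)$ which commutes with the scalar functions. It therefore equals $\exp(t\,\Theta X)$ for a measurable function $\Theta X:S^1\to\g$.

The product formulae for $\exp t(X+Y)$ and $\exp t[X,Y]$ hold in the Banach Lie group $C^1(S^1,G)$, and hence in $\overline L$. They also hold pointwise in $G$. Apply $\alpha$ and compare the two limits in measure, for rational $t$. This shows that $\Theta$ is linear and preserves brackets almost everywhere. The algebra $\lpol\g$ of trigonometric polynomials has countable dimension. So, for almost every $x$, we obtain a homomorphism of real Lie algebras
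\[
\Theta_x:\lpol\g\to\g,\qquad \Theta_xX=(\Theta X)(x).
\]

Its restriction $\sigma_x$ to the constants is either zero or an automorphism. If $\sigma_x=0$, then $\Theta_x=0$, since $[\g,\lpol\g]=\lpol\g$. The set $\exp\lpol\g$ generates a dense subgroup of $LG$, and therefore of $\overline L$. If $\Theta_x$ vanished on a set of positive measure, every element of $\alpha(\overline L)=\overline L$ would be central on that set, which is absurd.

So $\sigma_x$ is an automorphism for almost every $x$, and $\sigma_x^{-1}\Theta_x$ commutes with the adjoint action of $\g$. As $\g_\C$ is simple,
\[
\sigma_x^{-1}\Theta_x(fX)=\chi_x(f)X\qquad(X\in\g),
\]
where $\chi_x$ is a unital homomorphism from the algebra of real trigonometric polynomials to $\R$. Since $\chi_x(\cos)^2+\chi_x(\sin)^2=1$, the map $\chi_x$ is evaluation at a point $\psi(x)\in S^1$. Thus $\alpha(\gamma)=\sigma(\gamma\circ\psi)$ on the group generated by $\exp\lpol\g$. By density, the formula holds on $LG$.

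It remains to check regularity. Let $g_1,\dots,g_m$ generate a dense subgroup of $G$. The map $a\mapsto(a(g_j))_j$ is a smooth embedding of $\Aut G$ in $G^m$, and each $\sigma(g_j)$ lies in $\Lh G$. Hence $\sigma\in\Lh\Aut G$. Then $e(f\circ\psi)\in\Lh G$ for all smooth $f$, so $\psi$ is of class $\Hh$.

Finally, the constant loops determine $\sigma$, and the loops $e(f)$ then determine $\psi$.\halmos

\subsection{Normalising unitaries}

\begin{theorem}\label{th:normaliser}
If $U\in PU(\cH)$ normalises $\pi(\Lh G)$, there are unique $\sigma\in\Lh\Aut G$ and $\phi\in\WP$ such that
\[
U\pi(\gamma)U^*=\pi\bigl(\sigma(\gamma\circ\phi^{-1})\bigr)\qquad(\gamma\in\Lh G).
\]
\end{theorem}
\pf By theorem \ref{th:loops}(2), $U$ induces an automorphism of the topological group $\Lh G/Z_0$. It therefore induces an automorphism $\alpha$ of the quotient of this group by its centre, which is $\overline L$. Let $\sigma$ and $\psi$ be given by proposition \ref{pr:aut}. Two homomorphisms from a perfect group which agree modulo the centre are equal. Hence
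\begin{equation}\label{eq:normal}
U\pi(\gamma)U^*=\pi'(\gamma\circ\psi)\quad(\gamma\in LG),\qquad\text{where }\pi'=\pi\circ\sigma.
\end{equation}
Write $\sigma=\Ad(\gamma_0\zeta)\circ a$ as in \S\ref{ss:loops}. Conjugation by $\zeta\in L_{Z(G)}G$ preserves positive energy and the level \cite[\S4.3]{TL1}, and so does $a$. Thus $\pi'$ is again a representation as in theorem \ref{th:loops}, of level $\ell$. By proposition \ref{pr:shale}, $\psi$ has degree $1$.

We claim that $\psi$ agrees almost everywhere with a homeomorphism. The automorphism $\beta=\sigma^{-1}\alpha$ of $\overline L$ is given on $LG$ by $\gamma\mapsto\gamma\circ\psi$, and it fixes the constants. By proposition \ref{pr:aut}, $\beta^{-1}$ is given on $LG$ by $\gamma\mapsto\gamma\circ\psi_1$ for some $\psi_1\in\Hh(S^1,S^1)$.

Let $v$ be smooth with $0\le v\le\varepsilon$, and set $w=v\circ\psi_1\in\Hh$. The Poisson integrals $w_r$ are smooth, take values in $[0,\varepsilon]$, and tend to $w$ in $\Hh$. In $\overline L$ we therefore have
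\[
e(w_r\circ\psi)=\beta(e(w_r))\longrightarrow\beta(e(w))=e(v).
\]
Hence $w_r\circ\psi\to v$ in $\Hh$. By \eqref{eq:degree},
\[
\int v\,d\psi=\lim_{r\to1}\int w_r\circ\psi\,d\psi=\int w\,dx\ge0.
\]
So $d\psi$ is a positive distribution, and the lift $x+u(x)$ of $\psi$ agrees almost everywhere with a non--decreasing function. This function has no jumps, by \eqref{eq:norm}. It is not constant on any interval, for otherwise every $v=\lim w_r\circ\psi$ would be constant there. Since the degree is $1$, the claim follows.

Proposition \ref{pr:shale} now gives $\psi\in\WP$. Take $\phi=\psi^{-1}$. Then \eqref{eq:normal} extends to $\Lh G$ by continuity. Uniqueness follows from proposition \ref{pr:aut}.\halmos

\section{Positive energy representations of $\LZ$}\label{se:main}

A continuous projective representation of $\LZ$ is said to have positive energy if its restriction to $L_ZG$ does. We call $(\ell,\omega,Z\lambda)$ an admissible triple if the following hold:
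\begin{itemize}
\item $\ell$ is a non--negative integer;
\item $Z\lambda$ is an orbit of $Z$ in the level $\ell$ alcove;
\item $\omega$ is an alternating $\T$--valued bilinear form on $\Hom(\T,T/Z)$ such that $\omega(\alpha,\mu)=(-1)^{\ell\langle\alpha,\mu\rangle}$ for $\alpha$ in the coroot lattice, where $\langle\cdot,\cdot\rangle$ is the basic inner product.
\end{itemize}
By \cite[thm.~6.1]{TL1}, the admissible triples classify the irreducible positive energy representations of $L_ZG$. Each of these restricts to $LG$ as a finite sum of level $\ell$ modules with highest weights in $Z\lambda$, and satisfies \eqref{eq:intertwine} for $\phi\in\cD$.

\begin{theorem}\label{th:main}
Every irreducible positive energy representation $(\pi,\cH)$ of $L_ZG$ extends uniquely to a continuous projective representation of $\LZ$. The irreducible positive energy representations of $\LZ$ are thereby classified by the admissible triples. The Segal--Sugawara representation extends uniquely to a continuous projective representation $\rho$ of $\cW$, and
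\[
\rho(\phi)\pi(\zeta)\rho(\phi)^*=\pi(\zeta\circ\phi^{-1})\qquad(\phi\in\cW,\ \zeta\in\LZ).
\]
If the level is non--zero, the following hold as well.
\begin{enumerate}
\item Let $\phi$ be any homeomorphism of $S^1$. There is a unitary $U$ such that $\gamma\circ\phi^{-1}\in\Lh G$ and $U\pi(\gamma)U^*=\pi(\gamma\circ\phi^{-1})$ for all $\gamma\in LG$ if and only if $\phi\in\WP$.
\item The group $\cS=\pi(\LZ)\rho(\cW)$ is an open subgroup of finite index in the normaliser of $\pi(\LZ)$ in $PU(\cH)$.
\item $\cS$ is the closure of $\pi(L_ZG)\rho(\cD)$ in $PU(\cH)$. The map $\LZ\rtimes\cW\to\cS$ is open, and its kernel lies in the discrete group $Z(G)\times\langle\tau\rangle$.
\end{enumerate}
\end{theorem}
\pf The subgroup $\Lh G$ is open in $\LZ$ and meets $L_ZG$ in $LG$. By theorem \ref{th:loops}, $\pi$ is therefore continuous at $1$ for the topology of $\LZ$, and it extends. Conversely, $L_ZG$ is dense in $\LZ$. So a continuous representation of $\LZ$ is determined by its restriction to $L_ZG$, and has the same closed invariant subspaces. This gives the classification.

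Under the Segal--Sugawara representation, $\cH$ is a direct sum of modules $\cH_{c,h}$ with the same $c$. So $\rho$ extends by theorem \ref{th:vir}. The intertwining relation extends by lemma \ref{le:W} and density.

(1) If $\phi\in\WP$, take for $U$ the image under $\rho$ of a lift of $\phi$. The converse is proposition \ref{pr:shale}.

(2) By theorem \ref{th:loops}, $\pi(\Lh G)$ is closed. It is also connected and of finite index in $\pi(\LZ)$. So $\pi(\LZ)$ is closed, with identity component $\pi(\Lh G)$. Its normaliser $\cN$ is thus a closed subgroup of $PU(\cH)$ which normalises $\pi(\Lh G)$. Theorem \ref{th:normaliser} gives a homomorphism
\begin{equation}\label{eq:hom}
\cN\longrightarrow\Lh\Aut G\rtimes\WP.
\end{equation}
The image of $\cS$ contains $\Ad(\Lh G)\rtimes\WP$, which has finite index.

We claim that the kernel $\cN_0$ of \eqref{eq:hom} is finite. Let $U\in\cN_0$ and $\zeta\in L_ZG$. The commutator of $U$ and $\pi(\zeta)$ lies in the finite group $\cN_0\cap\pi(\LZ)=\pi(Z(G))$, and it depends on $\zeta$ only modulo $LG$. So a subgroup of finite index in $\cN_0$ centralises $\pi(L_ZG)$ in $PU(\cH)$. Taking commutators in $U(\cH)$, an element of this subgroup defines a character of $L_ZG$. Since $LG$ is perfect, this is a character of $Z$. By Schur's lemma, the character determines the element. This proves the claim.

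Hence $\cS$ has finite index in $\cN$. By \S\ref{ss:polish}, the continuous homomorphism $\LZ\rtimes\cW\to\cN$ is open. In particular $\cS$ is open in $\cN$.

(3) Being open in $\cN$, the group $\cS$ is closed in $PU(\cH)$. It contains $\pi(L_ZG)\rho(\cD)$ as a dense subgroup. If $\pi(\zeta)\rho(\phi)=1$, then \eqref{eq:hom} shows that $\Ad\zeta=1$ and $\phi\in\langle\tau\rangle$. Thus $\zeta$ is a constant in $Z(G)$.\halmos

\rmk By \cite[\S7]{TL1} and density, $\pi$ factors through $\Lh(G/Z)$ exactly when its level is a multiple of the basic level of $G/Z$.
\medskip

The main theorem also shows that theorem \ref{th:vir} is optimal for every non--trivial highest weight representation.

\begin{theorem}\label{th:virclosed}
Let $(c,h)$ be a unitary pair with $c>0$. Then $\rho_{c,h}$ is an isomorphism of topological groups from $\WP$ onto the closure of $\rho_{c,h}(\diff)$ in $PU(\cH_{c,h})$.
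\end{theorem}
\pf It suffices to show that $\rho_{c,h}(\phi_n)\to1$ implies $\phi_n\to1$ in $\WP$.

If $h=0$, then $L_{-2}v\otimes v-v\otimes L_{-2}v$ is a non--zero highest weight vector, and it generates a copy of $\cH_{2c,2}$ in $\cH_{c,0}^{\otimes2}$. We may therefore assume that $h>0$. The inequality \eqref{eq:domination} extends to $\cW$ by continuity. Apply it to the conjugates of $\phi_n$, with $(c,h)$ on the right hand side. By lemma \ref{le:criterion}, $\rho_{c',h'}(\phi_n)\to1$ projectively for every unitary pair $(c',h')$.

Let $\rho$ be the Segal--Sugawara representation on the level one vacuum module of $LSU_2$. By theorem \ref{th:main}(3), $\rho$ embeds $\WP$ as a closed subgroup of the projective unitary group. Decompose this module into countably many irreducible Virasoro modules. By a diagonal argument, any subsequence of $\rho(\phi_n)$ has a further subsequence converging to a unitary which is scalar on each summand. Along this subsequence, $\phi_n$ converges to some $\phi\in\WP$ such that $\rho(\phi)$ commutes with $\rho(\WP)$. So $\phi$ is central in $\WP$, and $\phi=1$.\halmos

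\section{Compact semisimple groups}\label{se:semisimple}

Let finally $K$ be a compact Lie group with semisimple Lie algebra, not necessarily connected. Let $G=G_1\times\dots\times G_m$ be the universal cover of its identity component, written as a product of simple factors, and let $q:\Lh G\to\Lh K$ be the induced map. We consider continuous projective representations $\pi$ of $LK$ whose pull--back to $LG$ is a finite sum of tensor products of highest weight modules, with a fixed level $\ell_j$ on the $j$th factor. Such representations are classified by Freed, Hopkins and Teleman \cite{FHT}.

\begin{theorem}
$\pi$ extends uniquely to $\Lh K$. The Segal--Sugawara representation $\rho$ extends uniquely to $\cW$ and intertwines $\Lh K$. If some $\ell_j$ is non--zero, a homeomorphism of $S^1$ is implemented, in the sense of theorem \ref{th:main}(1), if and only if it lies in $\WP$.
\end{theorem}
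\pf By lemma \ref{le:sobolev}(2) and the lifting theorem, the image of $q$ has finite index. So $q$ is open. By uniqueness of lifts, a smooth loop near $1$ in $\Lh K$ is thus the image of a smooth loop near $1$ in $\Lh G$. Theorem \ref{th:loops}, applied to each $LG_j$, shows that $\pi$ is continuous at $1$ and extends. Theorem \ref{th:vir} extends $\rho$.

By lemma \ref{le:W}, it is enough to prove \eqref{eq:intertwine} for $\zeta\in LK$ and $\phi\in\cD$. It holds when $\zeta\in q(LG)$. For a general $\zeta$, set
\[
\rho_1(\phi)=\pi(\zeta)^*\rho(\phi)\pi(\zeta),\qquad\rho_2(\phi)=\pi\bigl(\zeta^{-1}\cdot\zeta\circ\phi^{-1}\bigr)\rho(\phi).
\]
The loop $\zeta^{-1}\cdot\zeta\circ\phi^{-1}$ lies in the identity component $q(LG)$ of $LK$. So $\rho_1$ and $\rho_2$ are continuous projective representations of $\cD$, and they induce the same automorphisms of $\pi(q(LG))$.

As $LG$ is perfect, $\rho_1(\phi)\rho_2(\phi)^*$ lies in the commutant $\mathcal M$ of $\pi(q(LG))$. The algebra $\mathcal M$ is finite--dimensional and commutes with $\rho_2$. Hence $\rho_1\rho_2^*$ is a continuous homomorphism from $\cD$ to the compact Lie group $U(\mathcal M)/\T$. Such a homomorphism is trivial on the universal cover of $PSL_2(\R)$, which contains $\tau$. It is therefore trivial, since $\diff$ is simple \cite{He}. So $\rho_1=\rho_2$, which is \eqref{eq:intertwine}.

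The last assertion follows from proposition \ref{pr:shale}, applied to a factor $G_j$ with $\ell_j>0$.\halmos

\begin{thebibliography}{CDIT}

\bibitem[BP]{BP} E. Basor, D. Pickrell, {\it Loops in SU(2) and Factorization, II}, arXiv:2009.14267.

\bibitem[BK]{BK} H. Becker, A. S. Kechris, {\it The Descriptive Set Theory of Polish Group Actions}. Cambridge University Press, 1996.

\bibitem[BC]{BC} F. Bethuel, D. Chiron, {\it Some Questions Related to the Lifting Problem in Sobolev Spaces}, Contemp. Math. 446 (2007), 125--152.

\bibitem[BBM]{BBM} J. Bourgain, H. Brezis, P. Mironescu, {\it Lifting in Sobolev Spaces}, J. Anal. Math. 80 (2000), 37--86.

\bibitem[BN]{BN} H. Brezis, L. Nirenberg, {\it Degree Theory and BMO, Part I}, Selecta Math. 1 (1995), 197--263.

\bibitem[CDIT]{CDIT} S. Carpi, S. Del Vecchio, S. Iovieno, Y. Tanimoto, {\it Positive Energy Representations of Sobolev Diffeomorphism Groups of the Circle}, arXiv:1808.02384.

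\bibitem[DIT]{DIT} S. Del Vecchio, S. Iovieno, Y. Tanimoto, {\it Solitons and Nonsmooth Diffeomorphisms in Conformal Nets}, arXiv:1811.04501.

\bibitem[FHT]{FHT} D. S. Freed, M. J. Hopkins, C. Teleman, {\it Loop Groups and Twisted $K$--Theory III}, Ann. of Math. 174 (2011), 947--1007.

\bibitem[GW1]{GW1} R. Goodman, N. R. Wallach, {\it Structure and Unitary Cocycle Representations of Loop Groups and the Group of Diffeomorphisms of the Circle}, J. Reine Angew. Math. 347 (1984), 69--133.

\bibitem[GW2]{GW2} R. Goodman, N. R. Wallach, {\it Projective Unitary Positive--Energy Representations of Diff$(S^1)$}, J. Funct. Anal. 63 (1985), 299--321.

\bibitem[He]{He} M.-R. Herman, {\it Simplicit\'e du Groupe des Diff\'eomorphismes de Classe $C^\infty$, Isotopes \`a l'Identit\'e, du Tore de Dimension $n$}, C. R. Acad. Sci. Paris 273 (1971), 232--234.

\bibitem[HS]{HS} Y. Hu, Y. Shen, {\it On Quasisymmetric Homeomorphisms}, Israel J. Math. 191 (2012), 209--226.

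\bibitem[KR]{KR} V. G. Kac, A. K. Raina, {\it Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}. World Scientific, 1987.

\bibitem[NS]{NS} S. Nag, D. Sullivan, {\it Teichm\"uller Theory and the Universal Period Mapping via Quantum Calculus and the $H^{1/2}$ Space on the Circle}, Osaka J. Math. 32 (1995), 1--34.

\bibitem[Ne]{Ne} Yu. A. Neretin, {\it The Group of Diffeomorphisms of the Circle: Reproducing Kernels and Analogs of Spherical Functions}, arXiv:1601.02148.

\bibitem[Pa]{Pa} L. Panebianco, {\it Loop Groups and QNEC}, arXiv:2011.10491.

\bibitem[PP]{PP} D. Pickrell, B. Pittman-Polletta, {\it Unitary Loops and Factorization}, arXiv:0905.2911.

\bibitem[PS]{PS} A. Pressley, G. B. Segal, {\it Loop Groups}. Oxford University Press, 1986.

\bibitem[Sha]{Sha} D. Shale, {\it Linear Symmetries of Free Boson Fields}, Trans. Amer. Math. Soc. 103 (1962), 149--167.

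\bibitem[She]{She} Y. Shen, {\it Weil--Petersson Teichm\"uller Space}, Amer. J. Math. 140 (2018), 1041--1074; arXiv:1304.3197.

\bibitem[TT]{TT} L. A. Takhtajan, L.-P. Teo, {\it Weil--Petersson Metric on the Universal Teichm\"uller Space}, Mem. Amer. Math. Soc. 183 (2006), no. 861.

\bibitem[TL1]{TL1} V. Toledano Laredo, {\it Positive Energy Representations of the Loop Groups of Non Simply Connected Lie Groups}, Comm. Math. Phys. 207 (1999), 307--339; arXiv:math/0106196.

\bibitem[TL2]{TL2} V. Toledano Laredo, {\it Integrating Unitary Representations of Infinite--Dimensional Lie Groups}, J. Funct. Anal. 161 (1999), 478--508.

\bibitem[Wa]{Wa} A. J. Wassermann, {\it Operator Algebras and Conformal Field Theory III}, Invent. Math. 133 (1998), 467--538.

\end{thebibliography}
\end{document}
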